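\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}
\newcommand{\sS}{\mathcal S}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{The Campana--Peternell conjecture for minimal models in positive characteristic}
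\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a projective pair of dimension $n$ over $\Fp$, where $p>2n^2$. Suppose that $X$ is not uniruled and that $K_X+B$ is nef. We prove that $\kappa(K_X+B)\geq\kappa(D)$ whenever $D$ is effective and $K_X+B-D$ is pseudo-effective. For smooth minimal varieties under the same assumptions, we deduce Iitaka's conjecture for separable fibrations over a base of general type, and the surjectivity of the Albanese map in Kodaira dimension zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The abundance conjecture says that the numerical class of a nef canonical divisor controls its sections. Over $\mathbb C$, proofs in every dimension have recently appeared \cite{OAI0,HJL}. In characteristic $p$, the work has centred on threefolds. Xu and Zhang proved non-vanishing \cite{XZ}, and Zheng Xu proved abundance in numerical dimension two \cite{Xu}. The last case, numerical dimension one, is treated for $p>42$ in \cite{BWX} and for $p>3$ in \cite{OAIp}. These arguments use the threefold minimal model program and the geometry of boundary surfaces, so they do not extend to higher dimension.

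Campana and Peternell \cite{CPe} singled out the following consequence of abundance and the existence of minimal models. It contains the non-vanishing conjecture as the case $D=0$.

\medskip
\noindent\textbf{Campana--Peternell conjecture.} Let $X$ be a smooth projective variety and $D$ an effective $\Q$-divisor. If $K_X-D$ is pseudo-effective, then $\kappa(X)\geq\kappa(D)$.
\medskip

We prove it for non-uniruled minimal models of arbitrary dimension over $\Fp$, when $p$ is large compared with the dimension. No condition on the singularities is needed.

\begin{theorem}[Theorem \ref{main}]\label{intro}
Let $(X,B)$ be a projective pair of dimension $n$ over $\Fp$, with $p>2n^2$ and $K_X+B$ nef. Assume that $X$ is not uniruled or, more generally, not covered by a family of $(K_X+B)$-trivial rational curves. Let $D\geq0$ be a $\Q$-Cartier $\Q$-divisor such that $K_X+B-D$ is pseudo-effective. Then $\kappa(K_X+B-cD)\geq0$ for every rational $0\leq c<1$. In particular $\kappa(K_X+B)\geq\kappa(D)$.
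\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a smooth projective non-uniruled variety of dimension $n$ over $\Fp$, with $p>2n^2$ and $K_X$ nef.

\noindent(1) If $f:X\to Y$ is a separable fibration onto a smooth projective variety, then $\kappa(X)\geq\kappa(Y)$. If $K_Y$ is big, then $\kappa(X)=\kappa(K_{X_\eta})+\dim Y$, where $X_\eta$ is the generic fibre.

\noindent(2) If $\kappa(X)=0$, then the Albanese map of $X$ is surjective.
\end{corollary}

Part (1) assumes neither abundance nor any Frobenius condition on the fibres. Part (2) is Kawamata's theorem over $\mathbb C$ \cite{Ka}; for related results in characteristic $p$ see \cite{HPZ}. We do not prove abundance itself. What is missing is the statement that $\kappa=0$ forces $\nu=0$.

Over $\mathbb C$, Schnell \cite{Sch} studied how far the conjecture follows from non-vanishing, using singular metrics on direct images. That tool is absent here. Our key inequality rests instead on OpenAI's idea of comparing jets on a $\mathbb P^1$-bundle over $X\times X$ with jets along the diagonal \cite{OAI0}. We use it in the form with ordinary jets due to Cao--P\u aun and Hu--Ji--Liu (see \cite[Section 1]{HJL}). Those proofs also use good minimal models in lower dimension and the differentiation lemma of Ein--K\"uchle--Lazarsfeld \cite{EKL}. In characteristic $p$ the former are unknown and the latter is false, so both have to be replaced.

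\medskip
\noindent\textbf{Sketch of the proof of Theorem \ref{intro}.}
Let $L$ be a Cartier multiple of $K_X+B$, and pass to the base of its nef reduction. Define the slope of a subvariety $V$ through a generic point to be $\nu(L|_V)/\dim V$.

Bend and break bounds the cotangent sheaf in terms of $K$ and $L$ (Section 2). We show that this bound restores the differentiation lemma, so that the minimal slope determines the Seshadri constants of $L+tA$ as $t\to0$ (Section 4). It follows that a subvariety $W$ of minimal slope becomes the fibre of a fibration on a finite cover. If $W$ also has minimal dimension, the group configuration theorem shows that $W\times W$ has only the obvious subvarieties of minimal slope (Section 5).

The comparison of jets then writes a suitable divisor on $W$ as a difference of effective divisors, with a bound depending only on the dimension. Applying this near an exposed ray, we find that every pseudo-effective divisor on $W$ bounded by a multiple of $L$ is effective (Section 6). Finally, Wronskians and test ideals carry this from the fibre to the total space (Section 3), and we conclude by induction on the dimension of the base.

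\medskip
\noindent\textbf{Notation and conventions.}

$\bullet$ The ground field $k$ is countable and algebraically closed, of characteristic $p>0$. It lies in an uncountable algebraically closed field $\U$. Varieties are integral and projective. A \emph{model} of $X$ is a normal variety with a birational morphism to $X$. We often omit pullbacks from the notation.

$\bullet$ A \emph{pair} $(X,B)$ has $X$ normal, $B\geq0$ and $K_X+B$ $\Q$-Cartier. Apart from prime and canonical divisors, a divisor is a $\Q$-Cartier $\Q$-divisor unless we say otherwise.

$\bullet$ A point of $X(\U)$ is \emph{generic} if it lies in no proper $k$-subvariety. A subvariety of $X_\U$ is \emph{movable} if it has positive dimension and contains a generic point.

$\bullet$ We write $M\preceq M'$ if $M'-M$ is pseudo-effective, $M\lesssim M'$ if $M\preceq cM'$ for some $c>0$, and $M\asymp M'$ if $M\lesssim M'\lesssim M$. These relations restrict to movable subvarieties and can be tested after a surjective pullback.

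$\bullet$ A \emph{fibration} is a surjective morphism with geometrically irreducible generic fibre. Its \emph{fibre} is the reduced geometric generic fibre. It is \emph{separable} if the generic fibre is geometrically integral.

$\bullet$ $\varepsilon(P)$ is the Seshadri constant at a generic point $x$. The \emph{width} $w(P)$ is the supremum of $\mult_xD$ over effective $D\sim_\Q P$ on $X_\U$. If $P\preceq P'$ and $P'$ is big, then $w(P)\leq w(P')$. If $P$ is ample, then $w(P)\,\varepsilon(P)^{n-1}\leq P^n$, and $P^j\cdot V\geq\varepsilon(P)^j$ for movable $V$ of dimension $j$.

$\bullet$ We put $L_t=L+tA$, where $t>0$ is small and rational, and $A$ is ample and Cartier unless stated otherwise. The integer $m$ is sufficiently large and divisible.

\section{Preliminaries}

This section collects numerical facts and proves the bound on the cotangent sheaf. We freely use Fujita approximation \cite{Ta}, and the fact that a divisor is pseudo-effective if it is non-negative on all complete intersection curves on all models \cite[Theorem 2.22]{FL}.

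\subsection{Good models}

A normal variety is \emph{good} if it admits a finite surjection from a smooth variety. A good variety is $\Q$-factorial, and remains so over $\U$.

Every $X$ has a good model. Indeed, \cite{dJ} gives a smooth alteration $\widetilde X$ with an action of a finite group $\Gamma$ over $X$, such that $Z=\widetilde X/\Gamma$ is generically purely inseparable over $X$. The sheaf $\sO_Z\cap k(X)$ then defines a good model.

\subsection{Nef divisors}

\begin{lemma}\label{nef}
Let $\dim X=n$, let $L$ be nef and $A$ nef and big. Put $\nu=\nu(L)$ and $d=n-\nu$, so that $L_t^n$ has exact order $t^d$. If $d>0$, put $\alpha=L^\nu A^{d-1}$.

\noindent(1) If $P$ is nef and big and $M$ is nef, then $M\preceq n\frac{M\cdot P^{n-1}}{P^n}P$. The same holds if $X$ is good and $M$ is a movable prime divisor. In particular, a nef $M$ with $M\cdot\alpha=0$ satisfies $M\lesssim L$.

\noindent(2) Let $f:X\to Y$ be surjective and let $F$ be a component of its geometric generic fibre. If $N$ is nef on $Y$ and $f^*N\lesssim L$, then $\nu\geq\nu(L|_F)+\nu(N)$.

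\noindent(3) Let $d>0$, and let $N_1,\dots,N_j\lesssim L$ be nef with $N_1\cdots N_jA^{n-j}>0$. Then the curve class $N_1\cdots N_jL^{\nu-j}A^{d-1}$ is a positive multiple of $\alpha$.
\end{lemma}

\begin{proof}
(1) For nef $M$ this is Siu's inequality. A movable prime divisor has a distinct, numerically equivalent conjugate over $k$. After adding a small ample divisor, it therefore has a multiple without fixed components. Apply the nef case to the moving part and push forward. For the last claim take $P=L_t$ and let $t\to0$.

Comparing volumes shows that adding nef divisors $\lesssim L$ to $L$ does not change $\nu$. Hence (2) follows from the projection formula.

(3) The set of monomials in $N_1,\dots,N_j,L,A$ with positive intersection number satisfies the exchange property \cite[Theorem 4.6]{BH}. It contains $L^\nu A^d$, so it contains $N_1\cdots N_jL^{\nu-j}A^d$. The form
$$q(x,y)=x\cdot y\cdot N_2\cdots N_jL^{\nu-j}A^{d-1}$$
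has at most one positive eigenvalue by the Hodge index theorem, and it vanishes on the span of $L$ and $N_1$. So $q(L,\cdot)$ and $q(N_1,\cdot)$ are proportional, and both are positive on $A$. Thus we may replace $N_1$ by $L$, and repeat.
\end{proof}

Let $f:X\to Y$ be flat of relative dimension $e$. The Deligne pairing $\langle M_0\cdots M_e\rangle$ is a divisor on $Y$ whose degree on a curve $C$ is $M_0\cdots M_e\cdot f^{-1}(C)$. It is nef if the $M_i$ are. For $P$ ample, $\det f_*\sO(mP)$ has leading term $m^{e+1}\langle P^{e+1}\rangle/(e+1)!$ \cite{KM}.

\begin{lemma}\label{trivial}
Let $f:X\to Y$ be a flat fibration with $Y$ normal. If $L$ is nef and numerically trivial on the fibre $F$, then $L\equiv f^*N$ for a nef divisor $N$.
\end{lemma}

\begin{proof}
Put $N=\langle LA^e\rangle/(A^e\cdot F)$. By flatness, $L$ is numerically trivial on all fibres. Let $C$ be a smooth curve mapping to $Y$. By the Hodge index theorem, on each component of $X\times_YC$ the divisor $L$ is numerically the pullback of a divisor on $C$. The generic fibre over $C$ is connected, so all these divisors have the same degree, which must be $N\cdot C$.
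\end{proof}

\begin{definition}
A divisor on a $k$-variety $X$ is \emph{arithmetically nef} if, up to $\sim_\Q$, it is the pullback of a nef divisor under an $\Fp$-morphism from $X$ to a projective $\Fp$-variety.
\end{definition}

\begin{lemma}\label{torsion}
A Deligne pairing of arithmetically nef divisors is arithmetically nef on a model of the base. A numerically trivial, arithmetically nef divisor is torsion.
\end{lemma}

\begin{proof}
Spread the data out to projective $\Fp$-varieties and flatten. This gives the first claim. The second follows from Lemma \ref{trivial}, since numerically trivial divisors over $\Fp$ are torsion.
\end{proof}

\subsection{Bend and break}

For a nef Cartier divisor $L$ on a normal $n$-fold $X$, consider the condition
\begin{equation}\tag{U}
X\text{ has no movable rational curve }C\text{ with }L\cdot C=0.
\end{equation}
It passes to generically finite covers, to purely inseparable quotients and to fibres of fibrations. We put
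$$M_X=K_X+2(2n+1)pL.$$
The \emph{conormal sheaf} of a subfield of $k(X)$ is the saturated subsheaf of $\Omega_{X_\reg}$ spanned by the differentials of its elements.

\begin{proposition}\label{psef}
If $X$ is good and satisfies {\rm(U)}, then $K_X+(2n+1)L$ is pseudo-effective. For every $1$-foliation $\sF$ and every conormal sheaf $\sN$,
$$(p-1)c_1(\sF)\preceq K_X+(2n+1)pL,\qquad (p-1)c_1(\sN)\preceq pK_X+(2n+1)pL.$$
In particular $L$, $\pm K_X$ and $c_1(\sF)$ are all $\preceq M_X$.
\end{proposition}

\begin{proof}
Take a model dominating the Nash blow-up and the blow-up of the $n$-th Fitting ideal of $\Omega_X$. It carries a Cartier divisor $K^\sharp$ that pushes forward to $K_X$ and has the following property. For every map $u:C\to X$ from a smooth curve meeting $X_\reg$, the number $K^\sharp\cdot C$ is the degree of $u^*\Omega_X$, torsion included.

If $K_X+(2n+1)L$ is not pseudo-effective, there is a movable curve with $(K^\sharp+(2n+1)L)\cdot C<0$. Let $u$ be its normalization composed with a Frobenius map of degree $q$. By \cite[Theorem I.2.16]{Ko},
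$$\dim_{[u]}\mathrm{Hom}(C,X)\geq\dim\mathrm{Hom}(u^*\Omega_X,\sO_C)-\dim\mathrm{Ext}^1(u^*\Omega_X,\sO_C)=-qK^\sharp\cdot C+n(1-g(C)).$$
So $u$ deforms while fixing $b=-qK^\sharp\cdot C/n-O(1)$ points with generic images. By \cite[Proposition 3.5]{De}, one of these images lies on a rational curve of $L_t$-degree at most $2qL_t\cdot C/b$. This bound is less than $1$ for $t$ small and $q$ large, contradicting (U).

Now let $\pi:X\to X/\sF$ be the quotient. It is good, $pL$ descends to a Cartier divisor on it, and $\pi^*K_{X/\sF}=K_X-(p-1)c_1(\sF)$ \cite{Ek}. The first claim for $X/\sF$ gives the bound on $\sF$. For $\sF=\sN^\perp$ we have $c_1(\sF)=c_1(\sN)-K_X$, which gives the bound on $\sN$.
\end{proof}

\subsection{Slope stability}

Let $X$ be good and let $\gamma$ be a complete intersection curve on a model. Measure slopes of torsion-free sheaves on $X_\reg$ by $\gamma$. Put $L_{\max}(\sE)=\lim\mu_{\max}(F^{e*}\sE)/p^e$, and define $L_{\min}$ likewise. We use two standard facts \cite{RR}, \cite[Section 2]{La1}.

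\noindent(S1) $\mu_{\max}(S^i\sE)\leq iL_{\max}(\sE)$ and $\mu_{\min}(\wedge^2\sE)\geq2L_{\min}(\sE)$.

\noindent(S2) Both $L_{\max}(\sE)-\mu_{\max}(\sE)$ and $\mu_{\min}(\sE)-L_{\min}(\sE)$ are at most $\frac{\mathrm{rk}\,\sE-1}{p}\max\{L_{\max}(\Omega_X),0\}$.

The references state these for smooth varieties and products of ample or nef divisors. Their proofs, by the instability flag and the canonical connection, ignore subsets of codimension two. They need only that the degree is a discretely valued homomorphism on the class group which is non-negative on effective divisors. So they apply here.

The next statement is an analogue of a theorem of Campana--P\u aun \cite{CPa}. Its proof follows Langer \cite{La3}. It is the only source of the condition on $p$.

\begin{proposition}\label{omega}
Let $X$ be good of dimension $n$ and satisfy {\rm(U)}, and let $p>2n^2$. Every subsheaf $\sG\subset S^i\Omega_{X_\reg}$ of rank $r$ satisfies $c_1(\sG)\preceq2nri\,M_X$.
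\end{proposition}

\begin{proof}
Fix $\gamma$, and put $c=M_X\cdot\gamma$ and $\mu=\max\{\mu_{\max}(T_X),c\}$. Since $K_X\cdot\gamma\leq c$, we have $\mu_{\max}(\Omega_X)\leq n\mu$. By (S2),
$$L_{\max}(\Omega_X)\leq np\mu/(p-n+1)\leq2n\mu.$$
Suppose $\mu>c$, and let $\sF\subset T_X$ be the maximal destabilizing subsheaf. By (S2),
$$L_{\min}(\sF)\geq\mu-n(n-1)\mu/(p-n+1)>\mu/2.$$
So $\wedge^2\sF$ and $F^*\sF$ have no nonzero maps to $T_X/\sF$, and $\sF$ is a $1$-foliation. Its degree exceeds $c$, contradicting Proposition \ref{psef}. Hence $\mu=c$, and (S1) gives $c_1(\sG)\cdot\gamma\leq2nric$ for every $\gamma$.
\end{proof}

\section{Wronskians and descent along fibrations}

In this section we study fibrations on whose fibre the width of $L_t$ tends to zero. Let $f:X\to Y$ be a separable fibration with $X$ normal. Choose a separating transcendence basis of $k(X)/k(Y)$, and let $D^\beta$ be the associated $k(Y)$-linear Hasse derivatives.

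\begin{lemma}\label{poles}
There is an effective Cartier divisor $\Theta$, containing any given finite set of prime divisors, with the following properties. For $E\subset\Theta$ and $\phi\in k(X)$,
$$\ord_ED^\beta\phi\geq\ord_E\phi-|\beta|\ord_E\Theta.$$
For every other prime divisor $E$, each $D^\beta$ preserves $\sO_{X,E}$.
\end{lemma}

\begin{proof}
Extend the basis by a separating basis of $k(Y)/k$. This gives \'etale coordinates at all but finitely many $E$, and there the second property holds.

At any $E$, choose \'etale coordinates $y_i$ with $y_1$ a uniformizer. The Taylor homomorphism $\phi\mapsto\sum D^\beta\phi\,T^\beta$ sends $y_i$ to $y_i+\eta_i(T)$, a simple root of a polynomial over $k(X)[T]$. By Eisenstein's theorem, $\eta_i(y_1^cT)\in y_1\sO_{X,E}[[T]]$ for some $c$. The rescaled homomorphism therefore maps $\sO_{X,E}$ into $\sO_{X,E}[[T]]$, and multiplies $y_1$ by a unit. It suffices to take $\ord_E\Theta\geq c$.
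\end{proof}

Let $\mathcal V\subset k(X)$ be a $k(Y)$-subspace of dimension $r$. Suppose that every nonzero element of $\mathcal V\otimes_{k(Y)}\U$ vanishes to order at most $l$ at a generic point of the fibre. Then there are $\beta_1,\dots,\beta_r$ with $|\beta_i|\leq l$ such that the \emph{Wronskian} $\det(D^{\beta_i}\phi_j)$ of a basis is nonzero. A change of basis multiplies it by the determinant of the change, which lies in $k(Y)$.

\begin{proposition}\label{base}
Let $f:X\to Y$ be a fibration with fibre $F$. Let $L$ be nef with $w(L_t|_F)\to0$, and put $\nu_F=\nu(L|_F)$. After passing to models, there is a nef Cartier divisor $N$ on $Y$ such that:

\noindent(1) $f^*N\lesssim L$ and $\nu(L)=\nu_F+\nu(N)$;

\noindent(2) if $M$ is a divisor on a model of $Y$ and $f^*M\lesssim L$, then $M\lesssim N$;

\noindent(3) if $C$ is a movable curve with $N\cdot C=0$, then $L$ has numerical dimension $\nu_F$ on the component of $f^{-1}(C)$ dominating $C$.
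\end{proposition}

\begin{proof}
The statement is insensitive to purely inseparable base change. So we may assume that $f$ is separable and flat, of relative dimension $e$. We take Wronskians on the normalization of $X$.

Let $r$ be the rank of the vector bundle $f_*\sO(mL_t)$, and put $l=\lfloor m\,w(L_t|_F)\rfloor$. By Lemma \ref{poles}, the Wronskians of local bases define a nonzero section of $r(mL_t+l\Theta)-f^*\det f_*\sO(mL_t)$. Here $\Theta$ is independent of $m$ and $t$. Dividing by $rm$ and letting $m\to\infty$ gives
$$f^*N(t)\preceq L_t+w(L_t|_F)\Theta,\qquad\text{where }N(t)=\frac{\langle L_t^{e+1}\rangle}{(e+1)L_t^e\cdot F}.$$
Put $N_i=\langle L^iA^{e+1-i}\rangle$. Then $N(t)$ is a positive combination of these nef divisors, and the coefficient of $N_i$ has exact order $t^{\nu_F+1-i}$. Since $N(t)$ is bounded, $N_i\equiv0$ for $i>\nu_F+1$. Let $N$ be a Cartier multiple of $N_{\nu_F+1}$. Letting $t\to0$ gives $f^*N\lesssim L$.

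Claim (3) holds by the definition of $N$. For (2), intersect with $L^{\nu_F}A^{e-\nu_F}$ and push forward.

Finally put $b=\dim Y$ and $a_i=L_t^{e+i}\cdot f^*(N(t)+tA_Y)^{b-i}$, with $A_Y$ ample. Then $a_1\leq(e+1)a_0$, and the sequence $a_i$ is log concave. Hence
$$L_t^{e+b}\leq(e+1)^ba_0=O\big(t^{e-\nu_F}\,t^{b-\nu(N)}\big).$$
So $\nu(L)\leq\nu_F+\nu(N)$. The reverse inequality is Lemma \ref{nef}(2).
\end{proof}

\begin{definition}\label{rigid}
Let $L$ be nef on $W$. We call $(W,L)$ \emph{rigid} if $w(L_t)\to0$ and the following hold on every sufficiently high good model.

\noindent(R1) Every pseudo-effective divisor $M\lesssim L$ has $\kappa(M)\geq0$.

\noindent(R2) A pseudo-effective $\R$-divisor whose components are all $\lesssim L$ is effective.
\end{definition}

\begin{proposition}\label{descent}
Let $f:X\to Y$ be a separable fibration with fibre $F$, and let $M$ be a pseudo-effective divisor on $X$. Assume either that $M$ is vertical, or that $M\lesssim L$ for a nef $L$ with $(F,L)$ rigid. Then, after passing to models, $M\sim_\Q f^*M_Y+\Delta$ with $\Delta\geq0$ and $M_Y$ pseudo-effective.
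\end{proposition}

\begin{proof}
By (R1), we may assume that the horizontal part of $M$ is effective. Make $f$ equidimensional with $Y$ good. Write $M=f^*M_Y+\Delta$, where $\Delta\geq0$ and $\Delta$ omits at least one component over each prime divisor of $Y$. Then replace $X$ by a good model.

Among the $\R$-divisors $0\leq\Delta'\leq\Delta$ for which $M'=f^*M_Y+\Delta'$ is pseudo-effective, choose a minimal one. Then
\begin{equation}\label{minimal}
\text{no component $E$ of $\Delta'$ satisfies }E\lesssim M'.
\end{equation}
It suffices to show that $\Delta'=0$.

\emph{Step 1: $\Delta'$ is vertical.} Suppose that $E$ is a horizontal component, with coefficient $c>0$. Write $\sigma_v$ for the numerical asymptotic order of vanishing along a divisorial valuation $v$. By \eqref{minimal}, $\sigma_E(M')=0$. If $v$ is horizontal, then $\Delta'-\sigma_v(M')E_v$ is pseudo-effective on the fibre of a good model extracting $v$. So (R2) gives $\sigma_v(M')\leq v(\Delta')$.

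These two facts, and the condition on the width, persist on a smooth generically \'etale alteration of $X$ \cite{dJ}. It is enough to prove $E\lesssim M'$ there, for one prime divisor dominating $E$, because the relation pushes forward. So in this step we assume that $X$ is smooth, and replace $Y$ by the Stein factorization.

By \cite[Theorem 4.1]{Mu}, there is an ample Cartier divisor $G$ such that $\sO(D+G)\otimes\tau(\|D\|)$ is globally generated for every big Cartier divisor $D$. By subadditivity of test ideals, $v(\tau(\|D\|))\leq\sigma_v(D)$. Enlarge $G$ so that $|D+G|$ is always birational. Choose Cartier divisors $D_m$, supported on a fixed divisor, such that $D_m-mM'$ is ample with bounded coefficients.

On the normalized blow-up of the base ideal of $|D_m+G|$, write $D_m+G=Q+Z$, with $Q$ free and $Z$ the fixed part. On the generic fibre we have $Z\leq m\Delta'$, and $Z$ does not contain $E$. So $Q-mcE$ is big there. With $e=\dim F$, it follows that on the generic fibre
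$$\vol\big(Q-\tfrac12mcE\big)\geq2^{-e}\vol(Q).$$

Let $\mathcal V$ be the $k(Y)$-span of the global sections of $jQ$, and let $r=\dim\mathcal V$. Since $|Q|$ is free and birational, $r$ is asymptotic to the dimension of the complete series on the generic fibre. So for $j\gg0$, the elements of $\mathcal V$ vanishing to order at least $jmc/2$ along $E$ form a subspace of dimension at least $2^{-e-1}r$.

Take the Wronskian of a basis of $\mathcal V$ consisting of global sections, with $l=\lfloor j\,w((D_m+G)|_F)\rfloor$. It is a nonzero section of $r(j(D_m+G)+l\Theta)$. Its order along the horizontal divisor $E$ does not depend on the basis, so it is at least $2^{-e-2}rjmc$ by Lemma \ref{poles}. Since $w(L_t|_F)\to0$, we have $l/(jm)\to0$ as $m\to\infty$. Dividing by $rjm$ gives $2^{-e-2}cE\preceq M'$, contradicting \eqref{minimal}.

\emph{Step 2: $\Delta'=0$.} Otherwise let $i=\dim f(\Delta')$, and put $q(x,y)=x\cdot y\cdot f^*A_Y^i\cdot A^{\dim X-i-2}$. Then $q(\Delta',\Delta')<0$. This is Zariski's lemma if $i=\dim Y-1$, and follows from the Hodge index theorem if $i$ is smaller. Every component $E$ of $\Delta'$ has $q(f^*M_Y,E)=0$, so one of them has $q(M',E)<0$. For $t$ small, every effective divisor equivalent to $M'+tA$ then contains $E$ with coefficient bounded away from zero. This again contradicts \eqref{minimal}.
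\end{proof}

\section{Seshadri constants in positive characteristic}

In characteristic zero, a section vanishing to high order at a generic point also vanishes to high order along a Seshadri curve \cite{EKL}. This fails in characteristic $p$. For example, a general tangent plane section of the Fermat surface of degree $p^e+1$ has multiplicity at least $p^e$ at the point of contact. We recover the statement from a bound on twisted symmetric differentials.

The \emph{rank} of a space of sections is the rank of the subsheaf it generates.

\begin{lemma}\label{sections}
Let $X$ be as in Proposition \ref{omega}. Let $P$ be big, with $\theta M_X\preceq P$ for some $\theta>0$. For $m\gg0$ the following holds over $\U$. If $i\leq\theta m$ and $G\preceq mP$ is an integral divisor, then every subspace $\sS\subset H^0(X_\reg,S^i\Omega(G))$ satisfies
$$\dim\sS\leq C\,m^n\vol(P)\,\mathrm{rk}\,\sS,$$
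where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Fix a model with an ample divisor $Q\preceq P$ such that $Q^n\geq\vol(P)/2$. Let $\sE$ be the torsion-free sheaf generated by $\sS$ on this model, and let $r$ be its rank. Then $c_1(\sE)$ is the moving part of the linear system given by $\wedge^r\sS$. By Proposition \ref{omega}, this system lies in a class $\preceq(2n+1)rmP$ on $X$. Monotonicity of the volume then shows that the $Q$-slope of $\sE$ is at most $C'mQ^n$, with $C'=C'(n)$.

All Harder--Narasimhan slopes of $\sE$ are non-negative. So the part $\sE'$ with slopes greater than $2C'mQ^n$ has rank at most $r/2$.

Langer \cite[Theorem 3.3]{La2} proved the following bound for a torsion-free sheaf of rank $r$ on a normal $n$-fold with very ample $H$, when $\mu_{\max}\geq0$:
$$h^0\leq rH^n\binom{\mu_{\max}/H^n+\ln(r+1)+n}{n}.$$
Take $H$ to be a fixed multiple of $Q$. Since $\ln r=O(\ln m)$, we get $h^0(\sE/\sE')\leq C''rm^nQ^n$, with $C''=C''(n)$. Now repeat the argument with $\sS\cap H^0(\sE')$, and sum the geometric series.
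\end{proof}

\begin{proposition}\label{seshadri}
Given $n$ and $C_1\geq1$, there is $C_2$ with the following property. Let $Q$ be ample on a normal $n$-fold $Z$, and let $\lambda>\varepsilon(Q)$. Assume that for $m$ large and divisible and $i\leq C_2\lambda m$, every $\sS\subset H^0(Z_\reg,S^i\Omega(2mQ))$ satisfies
\begin{equation}\label{span}
\dim\sS\leq C_1\,h^0(mQ)\,\mathrm{rk}\,\sS .
\end{equation}
Then there is a movable subvariety $V$, of some dimension $j$, with $Q^j\cdot V\leq(C_2\lambda)^j$.
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is rational. Let $z$ be generic. Let $J_m(l)$ be the codimension in $H^0(mQ)$ of the sections of order at least $l$ at $z$. Consider the Okounkov body of a monomial valuation refining $\ord_z$ \cite{KK}. It is convex and contains $0$. Therefore $J_m(\mu m)\sim J(\mu)m^n$, where $0<J(2\mu)\leq2^nJ(\mu)$.

Let $B_z(\mu)$ be the common zero locus of all sections of $mQ$ of order at least $\mu m$ at $z$, as $m$ varies. Let $b(\mu)$ be its dimension at $z$. Then $b(\lambda)\geq1$. Fix an integer $R>4^nC_1$, and put $C_3=2R$ and $C_2=2C_3^{2n}$. For some $\mu=C_3^a\lambda$ with $0\leq a<n$, we have $b(\mu)=b(C_3\mu)$. Call this number $j$.

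Choose a $j$-dimensional component of $B_z(\mu)$ through $z$. As $z$ varies, it sweeps out a subvariety $I\subset Z\times Z$ of dimension $n+j$ containing the diagonal; here $z$ is the first coordinate. We use the fibres of the \emph{other} projection. For $y$ generic, let $V$ be a component through $y$ of $\{z':(z',y)\in I\}$. It is movable of dimension $j$.

\emph{Step 1: vanishing to order $\mu m$ along $V$ imposes at most $C_1J_m(2\mu m)$ conditions on $H^0(mQ)$.} Put $h=h^0(mQ)$, and filter $H^0(mQ)^{\otimes2}$ by the order along the diagonal. The $i$-th graded piece is a space of sections of $S^i\Omega(2mQ)$, of rank at most $J_m(i+1)-J_m(i)$. By \eqref{span}, the subspace $\mathcal R$ of sections of order at least $2\mu m$ satisfies
$$\dim\mathcal R\geq h^2-C_1hJ_m(2\mu m).$$

Let $\sigma\in\mathcal R$, and let $D$ be a differential operator of order at most $\mu m$ in the first variable, defined near $z$. Then $(D\sigma)(z,\cdot)$ is a section of $mQ$ of order at least $\mu m$ at $z$. So $D\sigma$ vanishes on $I$. Thus $\sigma(\cdot,y)$ has order at least $\mu m$ along $V$.

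The sections $\sigma(\cdot,y)$ span a space of dimension at least $\dim\mathcal R/h$. This is because a subsheaf of rank $r$ of a trivial bundle embeds in $\sO^r$. Step 1 follows. If $j=n$, it gives $Q^n\leq C_1(2\mu)^n$, and we are done.

\emph{Step 2: let $z$ be a generic point of $V$ over its field of definition. If $D\sim_\Q Q$ is effective and $\mult_zD\geq C_3\mu$, then $\mult_VD\geq\mu$.} Suppose not. Take independent generic points $z_1,\dots,z_R$ of $V$. By conjugation, there are effective divisors $D_i\sim_\Q Q$ with multiplicity at least $2R\mu$ at $z_i$ and less than $\mu$ at the other points.

The divisor $\frac m{2R}(D_1+\dots+D_{i-1})$ has multiplicity at least $\mu m$ at $z_1,\dots,z_{i-1}$, and less than $\mu m/2$ at $z_i$. Add to it an effective divisor missing $z_i$, so as to reach the class $mQ/2$, and then multiply by $H^0(mQ/2)$. This shows that vanishing to order $\mu m$ at $z_i$ imposes at least $J_{m/2}(\mu m/2)$ conditions independent of those at the earlier points. By Step 1,
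$$R\,2^{-n}J(\mu)\leq C_1J(2\mu)\leq2^nC_1J(\mu).$$
This contradicts the choice of $R$.

\emph{Step 3: the degree of $V$.} We follow \cite[Lemma 5.4]{HJL}. By Step 2 and the choice of $\mu$, the subvariety $V$ is a component of $B_z(C_3\mu)$. Take $q$ divisible, with $qQ$ very ample. General members $G_1,\dots,G_j\in|qQ|$ meet $V$ transversally in $q^jQ^j\cdot V$ points.

At each of these points, blow up the ideal $(G_1,\dots,G_j)+\mathfrak m^{q\mu}$, which has multiplicity $(q\mu)^{n-j}$. Let $E$ be the exceptional divisor. By Step 2, the sections of $mqQ$ of order at least $C_3\mu mq$ at $z$ are sections of $m(qQ-E)$. Together with the $G_i$, they have the blown-up points as isolated common zeros. So $qQ-E$ is nef. Comparing volumes gives
$$Q^n-\mu^{n-j}Q^j\cdot V\geq Q^n-(C_3\mu)^n.$$
Thus $Q^j\cdot V\leq C_3^n\mu^j\leq(C_2\lambda)^j$.
\end{proof}

\begin{definition}
Let $L$ be nef and Cartier on an $n$-fold $X$. The \emph{slope} of a movable subvariety $V$ is $\nu(L|_V)/\dim V$. We call $(X,L)$ \emph{stable} if $0<\nu(L)<n$ and every movable $V\neq X$ has larger slope than $X$.

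We call $(X,L)$ \emph{bounded} if $X$ is good, $p>2n^2$, there are no $L$-trivial movable curves, and
$$\vol(M_X+tA)=O(t^{n-\nu(L)}).$$
\end{definition}

Boundedness passes to higher good models, because pushing forward does not decrease the volume. If $V$ has dimension $j$ and slope $s$, then integrality of intersection numbers gives
\begin{equation}\label{liouville}
L_t^j\cdot V\geq t^{j(1-s)}.
\end{equation}

\begin{corollary}\label{lower}
If $(X,L)$ is bounded and $s$ is the least slope of a movable subvariety, then $\varepsilon(L_t)\geq ct^{1-s}$ for some $c>0$.
\end{corollary}

\begin{proof}
Lemma \ref{sections}, with $P=2(M_X+tA)$, gives \eqref{span} for $Q=L_t$ and $i\leq m$. The constant $C_1$ is independent of $t$. Apply Proposition \ref{seshadri} and \eqref{liouville}.
\end{proof}

\section{Subvarieties of minimal slope}

We first show that only finitely many members of a family of subvarieties of minimal slope pass through a generic point. We then classify such subvarieties in a product.

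\begin{lemma}\label{finite}
Let $L$ be nef on $X$, with $\varepsilon(L_t)\geq ct^{1-s}$ for some $c>0$ and $0<s<1$. Then every movable subvariety has slope at least $s$.

Let $V$ have slope $s$, let $b$ be its Hilbert point, and let $U\to T$ be the universal family over the $k$-closure of $b$. Then Proposition \ref{base} applies to $U\to T$, and the resulting divisor $N$ is positive on all movable curves. Moreover $U\to X$ is generically finite.
\end{lemma}

\begin{proof}
The first claim follows from $L_t^j\cdot V\geq\varepsilon(L_t)^j$. If $V$ has slope $s$ and dimension $j$, then
$$w(L_t|_V)\leq L_t^j\cdot V/\varepsilon(L_t)^{j-1}=O(t^{1-s}).$$
So Proposition \ref{base} applies.

Suppose that a movable curve $C$ has $N\cdot C=0$. The members parametrized by $C$ sweep out a movable subvariety of dimension $j+1$. By Proposition \ref{base}(3), $L$ has numerical dimension $sj$ on it. Its slope is less than $s$, which is impossible.

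Finally, a movable curve contracted by $U\to X$ would be $N$-trivial, since $N\lesssim L$. It would not be contracted in $T$. So no such curve exists.
\end{proof}

Let $(W,L)$ be stable, let $A$ be nef and big, and put $\nu=\nu(L)$ and $d=n-\nu$. Since $(\nu-1)/(n-1)<\nu/n$, we have
\begin{equation}\label{nopencil}
D\cdot L^\nu A^{d-1}>0\quad\text{for every movable prime divisor }D.
\end{equation}

\begin{proposition}\label{product}
Let $(W,L)$ be stable and bounded of slope $s$, with $L$ arithmetically nef. Give $W\times W$ the divisor $L_1+L_2$. Then every movable subvariety of $W\times W$ has slope at least $s$. Those of slope $s$ are $W\times W$ and the fibres of the two projections.
\end{proposition}

\begin{proof}
By Corollary \ref{lower}, Lemma \ref{finite} applies to $W\times W$. Suppose that $V$ is some other subvariety of slope $s$. Apply Lemma \ref{nef}(2) to the two projections of $V$. By stability, $V$ is generically finite and surjective over both factors. By Lemma \ref{nef}(1), $L_1\asymp L_2$ on $V$.

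\emph{Step 1: an algebraic group.} Let $g$ be the Hilbert point of $V$, and let $(x,y)$ be a generic point of $V$ over $k(g)$. Choose $(h,z)$ so that $(h,y,z)$ is conjugate to $(g,x,y)$ over $k$ and $x,y,z$ are independent. Then $g$ is algebraic over $k(x,y)$ by Lemma \ref{finite}, so it has transcendence degree $n$. It follows that $g,h,x$ are independent.

On the locus of $(x,z)$ over $\overline{k(g,h)}$ we again have $L_1\asymp L_2$, so this locus has slope $s$. Its Hilbert point $c$ is algebraic over $k(g,h)$. By Lemma \ref{finite} it is also algebraic over $k(x,z)$. Further, $g$ is algebraic over $k(h,c,x)$. As $x$ is independent of $(g,h,c)$, it follows that $g$ is algebraic over $k(h,c)$. Similarly $h$ is algebraic over $k(g,c)$.

Thus the six points have transcendence degree $n$ and are pairwise independent. In each of the triples $(g,h,c)$, $(g,x,y)$, $(h,y,z)$, $(c,x,z)$, every member is algebraic over the other two. All other triples are independent.

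This is the hypothesis of Hrushovski's group configuration theorem \cite[Chapter 5, Theorem 4.5]{Pi}. After an independent extension of $k$, the theorem gives a connected algebraic group $G$ and independent generic elements $g',x'$ of $G$, such that $g,x,y$ are interalgebraic with $g',x',g'x'$ respectively.

Choose $W'$ generically finite over both $W$ and $G$, realizing the relation between $x$ and $x'$, with $k(W')/k(G)$ normal. Choose $W''$ in the same way for $y$ and $g'x'$. On one component of the geometric generic fibre of the difference map $W'\times W''\dashrightarrow G$, the two pullbacks of $L$ are $\asymp$. Hence this holds on all components, as they are conjugate.

The automorphisms of $W'$ and $W''$ over $G$ permute these components. So all conjugates of $L$ on $W'$ are $\asymp L$, and likewise on $W''$. Let $N$ and $N''$ be the norms of $L$ from $W'$ and $W''$, on a projective model of $G$. Then $N\asymp g'^*N''$ for generic $g'$. Using two independent generic elements, we conclude that $N\asymp g'^*N$ for generic $g'$. Moreover $N\asymp L$ on $W'$, so $N$ is stable of slope $s$. It is arithmetically nef by Lemma \ref{torsion}.

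\emph{Step 2: the boundary of $G$.} Let $\overline G$ be a normal projective equivariant compactification \cite{Br}, with an ample divisor $A$. Let $G'$ be a good model of $\overline G$ on which $N$ is defined, and put $\alpha=N^\nu A^{d-1}$. We claim that $E\cdot\alpha=0$ for every prime divisor $E\subset G'$ that is exceptional or lies over the boundary.

Suppose first that the valuation $E$ is not $G$-invariant. Then $E$ is exceptional over $\overline G$, and also over a generic translate of the model $G'$. So it has degree zero against $(g'^*N)^\nu A^{d-1}$. By Lemma \ref{nef}(3), $E\cdot\alpha=0$.

An invariant $E$ appears on an equivariant model, obtained by repeatedly blowing up its centre. The vector fields of the action are tangent to it, so the dual volume form has a pole along $E$. This form has neither zeros nor poles on $G$. Since $K_{G'}\cdot\alpha\geq0$ by Proposition \ref{psef}, the claim follows.

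By the claim and \eqref{nopencil}, $G$ has no nonconstant regular function. In characteristic $p$ this forces $G$ to be semi-abelian \cite{Br}.

\emph{Step 3: a contradiction.} Let $G$ be an extension of an abelian variety $J$ by $\mathbb G_m^r$. Take for $\overline G$ the associated $(\mathbb P^1)^r$-bundle $\pi:\overline G\to J$. Its boundary $\xi$ is nef of numerical dimension $r$, and $\xi^r$ is numerically trivial on the boundary.

The pushforward of $N$ to $\overline G$ is numerically the sum of an effective boundary divisor and $\pi^*\Theta$, with $\Theta$ nef. By Step 2, both summands have $\alpha$-degree zero. A nef divisor on $J$ is numerically semi-ample, so $\Theta\equiv0$ by \eqref{nopencil}. The negativity lemma now gives $N\lesssim\xi$, and Lemma \ref{nef}(1) gives $\xi\lesssim N$. Hence $r=\nu>0$. By Lemma \ref{nef}(3), $\nu(N|_E)<r$ for every prime divisor $E\subset G'$ over the boundary.

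Let $\lambda\in\mathrm{Pic}^0(J)$ be the class attached to a nontrivial character of $\mathbb G_m^r$. On $G'$ we have $\pi^*\lambda\sim\sum a_EE$, with every $E$ over the boundary. If $F$ is the fibre of $G'\to J$, then $N^r\cdot F>0$, and the projection formula gives
$$(N^r\cdot F)\,\lambda\sim_\Q\sum a_E\,\pi_*(N^r\cdot E).$$
If $E$ does not dominate $J$, its term is zero, because $\nu(N|_E)<r$. If $E$ dominates $J$, its term is the pushforward of the Deligne pairing $\langle N^r\rangle$ of a flattening of $E\to J$. This pairing is numerically trivial, so it is torsion by Lemma \ref{torsion}.

Hence $\lambda$ is torsion, and a power of the character extends to a nonconstant regular function on $G$. This contradicts Step 2.
\end{proof}

\section{Proof of the main theorem}

We first prove that stable bounded varieties are rigid (Proposition \ref{special}). The general case is then reduced to this one.

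\subsection{A key inequality}

\begin{setting}\label{setting}
Let $(W,L)$ be stable and bounded, of dimension $n$ and slope $s$, with $L$ arithmetically nef. Let $H\asymp M_W$. Put
$$P=H+tA,\qquad v=\vol(P),\qquad\delta=t^{1-s},$$
so that $v$ has exact order $\delta^n$. In this subsection, $C$ denotes positive constants \emph{depending only on $n$}. The number $t$ is sufficiently small, depending on all the data.
\end{setting}

Fix $c>0$ with $cL_t\preceq P$. Take the moving part of $|m_0P|$ divided by $m_0$, for $m_0$ large, and add to it $cL_t$ and a small ample divisor. This gives an ample divisor $P'\preceq3P$ on a model of $W$, such that $P'^n\geq v/2$, $w(P')\geq w(P)/2$, and $P'-cL_t$ is nef.

\begin{lemma}\label{width}
We have $w(P)\leq Cv^{1/n}$. In particular, no movable prime divisor is $\lesssim M_W$.
\end{lemma}

\begin{proof}
By Lemma \ref{sections}, $P'$ satisfies \eqref{span} with $C_1=C$, for $i\leq\theta m$. Here $\theta>0$ is independent of $t$. By stability and \eqref{liouville}, $P'^j\cdot V/\delta^j\to\infty$ uniformly over all proper movable $V$ of dimension $j$. So Proposition \ref{seshadri} gives $\varepsilon(P')\geq v^{1/n}/C$. Hence $w(P')\leq Cv^{1/n}$.
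\end{proof}

\begin{proposition}\label{key}
Let $S$ be a Cartier divisor such that $H\pm2S$ are pseudo-effective. Then $aS\sim D_\infty-D_0$ for an integer $a\geq1$ and effective integral divisors $D_0,D_\infty\preceq CH$.
\end{proposition}

\begin{proof}
Subscripts $1,2$ denote pullbacks from the factors of $W\times W$. Let $Z$ be the $\mathbb P^1$-bundle compactifying the $\mathbb G_m$-torsor of $S_1-S_2$, with fibre coordinate $u$. Let $M$ be $P_1+P_2$ plus the two boundary sections. Then
$$\mathcal U:=H^0(Z,5mM)=\bigoplus_{|j|\leq5m}H^0(5mP+jS)\otimes H^0(5mP-jS)\,u^j .$$
For $|b|\leq1$ we have $P/2\preceq P+bS\preceq2P$. So $M$ has volume at least $v^2/C$.

A \emph{slice} is a geometric generic fibre of one of the two maps $Z\to W$. It is a $\mathbb P^1$-bundle over $W$. On a slice, $M$ has volume at least $v/C$, and $\mathcal U$ restricts to the complete series.

Take the moving part of $|m_0M|$ divided by $m_0$, for $m_0$ large. Add to it $P_1'+P_2'$ and a small ample divisor. We obtain an ample divisor $Q$ on a model $Z'$ of $Z$, with the following properties:

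\noindent$\bullet$ $5M-Q$ is big, and $Q^{2n+1}\geq v^2/C$;

\noindent$\bullet$ $Q$ has volume at least $v/C$ on slices, and degree at least $2$ on the generic $\mathbb P^1$.

\emph{Step 1: $\varepsilon(Q)\leq Cv^{1/n}$.} Suppose $\varepsilon(Q)>2\lambda$, where $\lambda=Rv^{1/n}$ and $R$ is a constant. Put $l=\lfloor\lambda m\rfloor$. Then $\mathcal U$ generates $2l$-jets at a generic point of $Z$.

Since $K_W\lesssim H$ and $\lambda\to0$, we have $c'K_W\preceq mP$ for $0\leq c'\leq2l$. By Lemma \ref{width}, every class $\preceq11mP$ has width at most $w_0:=Cmv^{1/n}$. Fix a generic point $x\in W$, and let $z_0=(x,x,1)$ be the point of the identity section over the diagonal.

For $y\in W_\reg$, take the $2l$-jet at $(y,y,1)$ along the fibre of the first projection. This maps $\mathcal U$ to the sections of a vector bundle $\sE$ on $W_\reg$. Its rank is $\rho=\binom{2l+n+1}{n+1}$, and its determinant is $\rho(10mP+c'K_W)$ with $0\leq c'\leq2l$.

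These sections generate $\sE$ generically. Indeed, the series on a slice is $\mathbb G_m$-invariant and does not depend on the slice. So it generates $2l$-jets at every point of the torsor lying over a generic point of $W$.

Put $b=\lceil\sqrt{lw_0}\rceil$. Let $\rho_1$ be the rank of the space of those sections that vanish to order at least $b$ at $x$. Complete $\rho_1$ of them to a generic basis of $\sE$ and take the determinant. This gives $\rho_1b\leq\rho w_0$.

A subsheaf of rank $\rho_1$ has image of length at most $\rho_1\binom{2l+n}n$ in $\sE/\mathfrak m_x^{2l+1}\sE$. So the image of $\mathcal U$ there has dimension at most
$$\rho\binom{b+n}n+\rho_1\binom{2l+n}n\leq C\,l^{2n+1}/\sqrt R .$$
This image determines the $2l$-jet at $z_0$. Put $r=\binom{l+2n+1}{2n+1}$. If $R$ exceeds a constant depending only on $n$, then the $2l$-jets of $\mathcal U$ at $z_0$ span at most $r/4$ dimensions.

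Now choose $r$ elements of $\mathcal U$, each homogeneous in $u$, whose $l$-jets are independent at a generic point. The determinant of these jets is a nonzero section of the determinant of the bundle of $l$-jets, and it is homogeneous in $u$. So it is a power of $u$ times a section of $G_1\boxtimes G_2$ on $W_\reg\times W_\reg$, where $G_1,G_2\preceq11rmP$. By the K\"unneth formula, its order at $z_0$ is at most $2rw_0$.

On the other hand, after a change of basis at least $3r/4$ of the chosen sections vanish to order greater than $2l$ at $z_0$. So the order of the determinant is at least $3rl/4$. For $R\geq C$ the two bounds contradict each other.

\emph{Step 2: a subvariety of small degree.} We check \eqref{span} for $Q$, with $C_1=C$ and $i\leq\theta m$. The sheaf $\Omega_Z$ lies in the logarithmic cotangent sheaf, which is an extension of $\sO$ by $\Omega_1\oplus\Omega_2$. After filtering, we may therefore assume that
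$$\sS\subset\bigoplus_{|j|\leq10m}H^0\big(S^{i_1}\Omega(10mP+jS)\big)\otimes H^0\big(S^{i_2}\Omega(10mP-jS)\big)u^j .$$
Lemma \ref{sections} extends to direct sums, again by filtering. Evaluate $\sS$ successively at generic values of the first factor, the second factor and $u$. The dimension drops by factors of at most $Cm^nv$, $Cm^nv$ and $20m+1$. This proves \eqref{span}.

By Step 1 and Proposition \ref{seshadri}, there is a movable $V\subset Z'$ of some dimension $j$ with
$$Q^j\cdot V\leq Cv^{j/n}.$$
If $V$ were a union of fibres over $W\times W$, then Proposition \ref{product} and \eqref{liouville} would give $Q^j\cdot V\geq(c\delta)^{j-1}$. This is too large. So $V$ is generically finite over its image in $W\times W$. By \eqref{liouville}, this image has slope $s$. By Proposition \ref{product}, it is $W\times W$ or a fibre of a projection.

In the second case $V$ is a multisection of a slice, and we put $V_0=V$. In the first case let $V_0$ be a component of the intersection of $V$ with a slice through a generic point of $V$. Then $(P'^n)(Q^n\cdot V_0)\leq Q^{2n}\cdot V$. In both cases $V_0$ is a movable multisection of a slice, with $Q^n\cdot V_0\leq Cv$.

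\emph{Step 3: the divisors.} Lemma \ref{nef}(1) gives $V_0\preceq CQ$ on a good model of the slice. Hence $CM-V_0$ is big on the slice itself, after increasing $C$.

Write the equation of $V_0$ as $\phi=\phi_0+\phi_1u+\dots+\phi_au^a$, with $a\geq1$ and $\phi_0\phi_a\neq0$. Let $D_0$ and $D_\infty$ be the divisors of $\phi_0$ and $\phi_a$, ordered so that $aS\sim D_\infty-D_0$. Some nonzero section of $mCM$ is divisible by $\phi^m$. Its extreme coefficients in $u$ are divisible by $\phi_0^m$ and $\phi_a^m$. Therefore $D_0,D_\infty\preceq2C(H+tA)$.

As $t\to0$, these divisors have bounded degree, so they have finitely many numerical classes. For a suitable $t$ we thus get $D_0,D_\infty\preceq2CH$. Their components are not movable by Lemma \ref{width}, so they are defined over $k$.
\end{proof}

\subsection{A special case}

\begin{proposition}\label{special}
If $(W,L)$ is stable and bounded, and $L$ is arithmetically nef, then $(W,L)$ is rigid.
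\end{proposition}

\begin{proof}
The hypotheses hold on all good models of $W$, so it suffices to argue on $W$. By Lemma \ref{width}, $w(L_t)\to0$.

Suppose $S\equiv0$, and apply Proposition \ref{key} with $H=\eta M_W$ for $\eta$ small. The integral divisors $D_0$ and $D_\infty$ must vanish, so $S$ is torsion. A numerical relation among the prime divisors $E\lesssim M_W$ would therefore give a pencil, contradicting Lemma \ref{width}. So their classes are linearly independent. They span a closed simplicial cone $\mathcal C$.

Consider the real span of the rational classes $S$ with $\pm S\lesssim M_W$. Let $\Phi$ be its intersection with the pseudo-effective cone. Then $\Phi$ is a closed pointed cone containing $\mathcal C$, and $M_W$ lies in its relative interior. We claim that $\Phi=\mathcal C$. By Straszewicz's theorem, it suffices to show that $\mathcal C$ contains every exposed ray $\R_{\geq0}\,e$ of $\Phi$.

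Let $\gamma$ be a linear form that is non-negative on $\Phi$ and vanishes exactly on this ray. Take rational classes $S\in\Phi$ tending to $e$. Put $H=2S+\eta M_W$, with $\eta>0$ tending to $0$. Apply Proposition \ref{key} to a common multiple of $S$ and $H$ for which $S$ becomes Cartier, and divide.

We obtain $D\in\mathcal C$ with $S\preceq D\preceq CH$, \emph{where $C$ does not depend on $S$ or $\eta$}. Hence $\gamma(D)\to0$, while $D$ stays bounded and bounded away from $0$. Any limit of these classes is a positive multiple of $e$ lying in $\mathcal C$. This proves the claim. Since $L\preceq M_W$, both (R1) and (R2) follow.
\end{proof}

\subsection{The general case}

It remains to show that boundedness is inherited by the bases and fibres that occur in the induction.

\begin{lemma}\label{inherit}
Let $X$ be normal of dimension $n$, with $p>2n^2$. Let $L$ be nef and not big, satisfying {\rm(U)}, and let $A$ be nef and big. With the notation of Lemma \ref{nef}, assume $K_X\cdot\alpha\leq0$.

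Let $f:X\to Y$ be a separable fibration with fibre $F$. Let $N$ be a nef Cartier divisor on $Y$, positive on movable curves, with $f^*N\lesssim L$ and $\nu(L)=\nu(L|_F)+\nu(N)$. Then some model of $(Y,N)$ is bounded.
\end{lemma}

\begin{proof}
Passing to a model does not change $K_X\cdot\alpha$. So we may assume that $Y$ is good and $f$ is equidimensional. Let $\sN$ be the conormal sheaf of $k(Y)$. Proposition \ref{psef}, applied on a good model of $X$, gives $f^*K_Y\cdot\alpha\leq c_1(\sN)\cdot\alpha\leq0$. Hence
$$f^*(M_Y+tA_Y)\cdot L_t^{n-1}\leq O(t^d).$$
Let $M$ be the moving part of $|m(M_Y+tA_Y)|$, divided by $m$. By Lemma \ref{nef}(1), $f^*M\preceq cL_t$, with $c$ independent of $m$ and $t$. Put $b=\dim Y$. Then
$$M^b\,(L_t^{n-b}\cdot F)\leq c^bL_t^n.$$
So $M^b=O(t^{b-\nu(N)})$. Let $m\to\infty$.
\end{proof}

From now on $k=\Fp$. Let $(X_0,B)$ be a pair as in Theorem \ref{intro}, and let $A$ be ample on $X_0$. Let $L$ be a Cartier multiple of $K_{X_0}+B$, put $\nu=\nu(L)$, and assume that $L$ is not big.

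Let $X$ be normal and generically finite over $X_0$. Call a prime divisor $E\subset X$ \emph{null} if it is exceptional over $X_0$ or if $\nu(L|_E)<\nu$.

\begin{definition}
A fibration $f:X\to Y$ with fibre $F$, together with a nef Cartier divisor $N$ on $Y$, is \emph{admissible} if the following hold.

\noindent(A1) $K_X\sim_\Q K_{X_0}+B+\Gamma$, where every component of $\Gamma$ with positive coefficient is null.

\noindent(A2) $k(Y)$ is algebraically closed in $k(X)$, and $N$ is positive on movable curves.

\noindent(A3) $f^*N\lesssim L$ and $\nu=\nu(L|_F)+\nu(N)$.
\end{definition}

These conditions are preserved on passing to models.

\begin{lemma}\label{fibre}
Let $(f,N)$ be admissible. Put $e=\dim F$ and $\nu_F=\nu(L|_F)$, and assume $\nu_F<e$. Let
$$\beta=f^*A_Y^{\dim Y}\cdot L^{\nu_F}A^{e-\nu_F-1}.$$

\noindent(1) $K_X\cdot\beta\leq0$.

\noindent(2) If $f$ is not separable, there is $\phi\in k(X)\setminus k(Y)$ whose polar divisor has $\beta$-degree zero. Moreover $\phi$ lies in every intermediate field over which $k(X)$ is separable.
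\end{lemma}

\begin{proof}
(1) Since $L\cdot\beta=0$, it suffices to show that $E\cdot\beta=0$ for null $E$. Suppose $E\cdot\beta>0$. Then $E$ dominates $Y$. Also $A_Y^{\dim Y}$ is numerically proportional to $N^{\nu(N)}A_Y^{\dim Y-\nu(N)}$. So Lemma \ref{nef}(3), with an ample divisor in place of $A$, gives $\nu(L|_E)=\nu$. Hence $E$ is exceptional over $X_0$.

Let $\Sigma$ be a component of the geometric generic fibre of $E$ over its image in $X_0$. Since $\nu(L+f^*N)=\nu$, Lemma \ref{nef}(2) gives $f^*N|_\Sigma\equiv0$. By (A2), $f(\Sigma)$ is a point. So the general fibres of $E\to Y$ are contracted in $X_0$. Both $L$ and $A$ come from $X_0$, so $E\cdot\beta=0$. This is a contradiction.

(2) Let $\sN$ be the conormal sheaf of $k(Y)$, and let $r$ be its rank. By (1) and Proposition \ref{psef}, $c_1(\sN)\cdot\beta\leq0$. The forms $dy_1\wedge\dots\wedge dy_r$, with $y_i\in k(Y)$, are sections of $\det\sN$ on the generic fibre. So their ratios have polar divisors of $\beta$-degree zero. These ratios lie in the stated intermediate fields.

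Suppose that they all lie in $k(Y)$. Fix $y_1,\dots,y_r$ with independent differentials, and extend them to a $p$-basis of $k(X)$. Then the derivations $\partial/\partial y_1,\dots,\partial/\partial y_r$ preserve $k(Y)$. Their common kernel in $k(Y)$ has index at most $p^r$. This kernel is $k(Y)\cap k(X)^p$, which equals $k(Y)^p$ by (A2). So $r=\dim Y$, and $f$ is separable.
\end{proof}

\begin{proposition}\label{induction}
Let $(f:X\to Y,N)$ be admissible and separable. Every divisor $M\asymp N$ on a model of $Y$ has $\kappa(M)\geq0$.
\end{proposition}

\begin{proof}
We use induction on $\dim Y$. There is nothing to prove if $N$ is big. Otherwise the least slope $s$ on $(Y,N)$ satisfies $0<s<1$. By (A1), Lemma \ref{inherit} applies, so we may assume that $(Y,N)$ is bounded.

Choose a movable $V\subset Y$ of slope $s$ and of minimal dimension. By Corollary \ref{lower} and Lemma \ref{finite}, its Hilbert point $b$ is algebraic over $k(Y)$. Choose a power $q$ of $p$ such that $k(b)^q$ is separable over $k(Y)$. Put $k(U)=k(Y)k(b)^q$, and let $k(T)$ be the algebraic closure of $k(b)^q$ in $k(U)$.

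We obtain a fibration $g:U\to T$ which differs from the universal family only by birational and purely inseparable maps. Its fibre $W$ is birational to $V$, and $(W,N)$ is stable. Let $N_T$ be given by Proposition \ref{base}. It is positive on movable curves by Lemma \ref{finite}. Let $X'$ be a model of the normalization of $X$ in $k(X)k(U)$, chosen so that it maps to $U$.

\emph{Step 1: $X'$ satisfies {\rm(A1)}.} Let $\widehat X\to X$ be the Galois closure. It suffices to show that every ramified prime divisor $E\subset\widehat X$ is null. Take $\sigma\neq1$ in the inertia group of $E$. Some conjugate $h_1$ of the map $\widehat X\dashrightarrow T$ differs from $h_2=h_1\sigma$. The two maps agree on $E$.

Let $T'\subset T\times T$ be the image of $(h_1,h_2)$. Suppose $\dim T'=\dim T$. Then the second member of the family is defined over the algebraic closure of the field of the first, and it contains a generic point of the first. The two members would then coincide, giving $h_1=h_2$. So $\dim T'>\dim T$.

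By Lemma \ref{nef}(2), the nef divisor $N'=h_1^*N_T+h_2^*N_T$, taken on a model of $\widehat X$, has numerical dimension greater than $\nu(N_T)$. On $E$ its numerical dimension is at most $\nu(N_T)$. Since $N'\lesssim L$, Lemma \ref{nef}(3) gives $\nu(L|_E)<\nu$.

\emph{Step 2: $(X'\to T,N_T)$ is admissible and separable.} Let $F'$ be its fibre. It maps to $W$, with fibre birational to $F$. By Lemma \ref{nef}(2), Proposition \ref{base}(1) and (A3),
$$\nu\geq\nu(L|_{F'})+\nu(N_T)\geq\nu(L|_F)+\nu(N|_W)+\nu(N_T)=\nu .$$
So equality holds throughout, and the fibration is admissible.

If it were not separable, Lemma \ref{fibre}(2) would give a function in $k(U)$ that is nonconstant on $W$. Let $G$ be the moving part of its pencil on $W$. By Lemma \ref{nef}(1), $G\lesssim L$ on $F'$. Then Lemma \ref{nef}(2) and the equalities above give $\nu(N|_W+G)=\nu(N|_W)$. This contradicts \eqref{nopencil}. In particular $g$ is separable.

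\emph{Step 3: conclusion.} The normalization of $F'$ has canonical divisor at most $K_{X'}|_{F'}$, because the conductor is effective. By Lemma \ref{fibre}(1), Lemma \ref{inherit} applies to its map to $W$. So a model of $(W,N)$ is bounded. The divisor $N|_W$ is arithmetically nef, as it is pulled back from the $\Fp$-variety $Y$. By Proposition \ref{special}, $(W,N)$ is rigid.

Choose a rational $\eta>0$ such that $M-\eta g^*N_T$ is pseudo-effective. Proposition \ref{descent} gives
$$M\sim_\Q g^*(M_T+\eta N_T)+\Delta,$$
with $\Delta\geq0$ and $M_T$ pseudo-effective. By Proposition \ref{base}(2), $M_T+\eta N_T\asymp N_T$. By induction, this divisor has an effective multiple. So $M$ has one on $U$, and hence on $Y$ by taking norms.
\end{proof}

\begin{theorem}\label{main}
Let $(X_0,B)$ and $D$ be as in Theorem \ref{intro}. Then $\kappa(K_{X_0}+B-cD)\geq0$ for every rational $0\leq c<1$.
\end{theorem}

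\begin{proof}
If $L$ is big, so is $K_{X_0}+B-cD$. Otherwise consider the nef reduction of $L$ \cite{BCE}. It exists over $\U$, and by uniqueness it is defined over $k$. Let $f:X\to Y$ be a model of it, with $k(Y)$ algebraically closed in $k(X)$.

By flattening and Lemma \ref{trivial}, we may assume that a multiple of $L$ is numerically equivalent to $f^*N$, with $N$ nef and Cartier. Since $k=\Fp$, this is a $\Q$-linear equivalence. By the defining property of the nef reduction, $N$ is positive on movable curves. So $(f,N)$ is admissible. It is separable by Lemma \ref{fibre}(2), because $\nu_F=0$ and $A$ is big on $F$.

As $D\lesssim L$, the divisor $D$ is vertical. By Proposition \ref{descent},
$$K_{X_0}+B-D\sim_\Q f^*M_Y+\Delta,$$
with $\Delta\geq0$ and $M_Y$ pseudo-effective. Necessarily $M_Y\lesssim N$. Therefore
$$K_{X_0}+B-cD\sim_\Q f^*(cM_Y+c'N)+c\Delta$$
for some rational $c'>0$. Since $cM_Y+c'N\asymp N$, Proposition \ref{induction} completes the proof.
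\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By Proposition \ref{psef}, $f^*K_Y\preceq c_1(\sN)\lesssim K_X$, where $\sN$ is the conormal sheaf of $k(Y)$. So Theorem \ref{main} gives $\kappa(X)\geq\kappa(Y)$.

If $K_Y$ is big, the theorem also shows that $K_X-\eta f^*A_Y$ has an effective multiple for small $\eta>0$. For $R\gg0$ we then get
$$\kappa(X)=\kappa(K_X+Rf^*A_Y)=\kappa(K_{X_\eta})+\dim Y.$$

(2) Suppose that the Albanese map is not surjective. Divide its image by its scheme-theoretic stabilizer. We obtain a positive-dimensional subvariety $Y$ of an abelian variety, with trivial stabilizer. No nonzero invariant vector field is tangent to $Y$, so the Gauss map of $Y$ is nonconstant.

Let $X_e$ be the normal purely inseparable quotient of $X$ with function field $k(X)^{p^e}k(Y)$. Let $\sN_e$ be the conormal sheaf of $k(Y)$ on $X_e$. It is generically generated by invariant forms, so $c_1(\sN_e)$ is effective. Since $X_{e+1}=X_e/\sN_e^\perp$, we have after pullback
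$$K_{X_{e+1}}=pK_{X_e}-(p-1)c_1(\sN_e).$$
By induction $K_{X_e}\lesssim K_X$. Then $c_1(\sN_e)\lesssim K_X$ by Proposition \ref{psef}.

For $e\gg0$, the variety $X_e$ is separable over $Y$, so the sections of $\det\sN_e$ coming from invariant forms define the Gauss map of $Y$. Thus $\kappa(\det\sN_e)\geq1$, and Theorem \ref{main} gives $\kappa(X)\geq1$.
\end{proof}

\end{document}
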